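\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\reg}{\int^{\mathrm{reg}}}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\bq}{\mathbf q}

\begin{document}

\title{Simultaneous non-vanishing of four twisted modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi_1,\dots,\chi_4$ be Dirichlet characters and let $t_1,\dots,t_4$ be real. We prove unconditionally that $\prod_{j=1}^4L(1/2+it_j,f\otimes\chi_j)\neq0$ for a positive proportion of the weight $2$ newforms $f$ of any large prime level $q$, unless the root numbers forbid it. Michel and VanderKam proved this for three twists, and the analogue for four Dirichlet $L$-functions modulo a given prime is known under the Generalized Riemann Hypothesis. The proof uses no moment of the $L$-functions beyond the fourth. As a consequence, over any abelian number field of degree at most $7$, and subject to the same sign condition, $J_0(q)$ has a quotient of dimension $\gg q$ with finite Mordell--Weil group.
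\end{abstract}

\maketitle

\section{Introduction}

The twisted central values of weight $2$ newforms of prime level $q$ control the points of the Jacobian $J_0(q)$ over abelian number fields, and this has made their non-vanishing a basic problem. Duke \cite{D} showed that a fixed twist is non-zero for $\gg q/(\log q)^2$ forms. For the untwisted value, Kowalski and Michel \cite{KM} and VanderKam \cite{V} obtained a positive proportion, and Iwaniec and Sarnak \cite{IS} reached $1/2-\eps$ of the even forms.

To work over a number field one needs several twists of the same form to be non-zero. Kowalski, Michel and VanderKam \cite{KMV} obtained results of this kind from the mollified fourth moment. Michel and VanderKam \cite{MV} then proved that three twists, satisfying some technical conditions, are simultaneously non-zero for a positive proportion of forms. Zacharias \cite{Z1} proved the analogue for three Dirichlet $L$-functions modulo a prime. Recently Bui, Florea and Milinovich \cite{BFM,BFM2} reached four Dirichlet $L$-functions under the Generalized Riemann Hypothesis (GRH). Without GRH they obtain $q^{1/3-\eps}$ characters.

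The step from three to four meets the same obstacle in both families. The usual proof that $k$ values are non-zero for a positive proportion applies H\"older's inequality, and needs a sharp bound for a mollified moment of order larger than $k$. No such bound is known beyond the fourth moment. The fifth moment estimates of K\i ral and Young \cite{KY} and of Blomer and Khan \cite{BK} lose a power of $q$, and \cite{BFM} uses GRH to bound the sixth.

In this paper we show that the higher moment can be dispensed with. Let $\mathcal F(q)$ be the set of newforms of weight $2$ for $\Gamma_0(q)$, so that $|\mathcal F(q)|\sim q/12$.

\begin{thm}\label{main}
Let $\chi_1,\dots,\chi_4$ be primitive Dirichlet characters and $t_1,\dots,t_4\in\mathbb R$. Let $q$ be a sufficiently large prime such that $\chi_j(-q)$ has the same value for all $j$ with $\chi_j$ real and $t_j=0$. Then
\[
\Big|\Big\{f\in\mathcal F(q):\prod_{j=1}^4L(\tfrac12+it_j,f\otimes\chi_j)\ne0\Big\}\Big|\gg q,
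\]
with an implied constant depending only on the $\chi_j$ and $t_j$.
\end{thm}

The condition on $q$ is necessary, since without it every $f$ has a factor with root number $-1$. There is no restriction on the parities or conductors of the characters.

\begin{cor}\label{jac}
Let $K$ be an abelian number field of degree at most $7$. Let $q$ be a sufficiently large prime with $\chi(-q)=1$ for every quadratic character $\chi$ of $K$. Then $J_0(q)$ has a quotient $A$, defined over $\Q$ and of dimension $\gg_Kq$, such that $A(K)$ is finite.
\end{cor}

Three twists give such a statement only for cyclic fields of degree at most $5$. We have not been able to remove GRH from the theorem of \cite{BFM} itself. Our method needs a fourth moment twisted by Dirichlet polynomials of total length greater than $q^{1/3}$, which is far beyond what is known for Dirichlet characters modulo a single prime.

For newforms such a formula can be proved, and it is our first ingredient. By a \emph{twist} we mean a pair $\xi=(\chi,z)$ with $\chi$ primitive, of conductor $D$ say, and $z\in\mathbb C$. Put
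\[
\xi(n)=\chi(n)n^{-z},\qquad \xi^{-1}=(\overline\chi,-z),\qquad L_f(\xi)=L(\tfrac12+z,f\otimes\chi).
\]
If $\epsilon_f$ is the root number of $f$ and $q\nmid D$, then
\begin{equation}\label{fe}
L_f(\xi)=\epsilon_f\,\xi(q)\gamma(\xi)L_f(\xi^{-1}),\qquad
\gamma(\xi)=\frac{\tau(\chi)^2}{D}\Big(\frac D{2\pi}\Big)^{-2z}\frac{\Gamma(1-z)}{\Gamma(1+z)}.
\end{equation}
Let $\lambda(n)$ be random Hecke eigenvalues, with the $\lambda(p)$ independent and Sato--Tate distributed, and let $L(\xi)$ be the corresponding Euler product. For $\boldsymbol\xi=(\xi_1,\dots,\xi_4)$ and $\Re z_j>0$ put
\[
\mathcal Z_\ell(\boldsymbol\xi)=\E\Big(\lambda(\ell)\prod_{j=1}^4L(\xi_j)\Big).
\]
This continues meromorphically to $\Re z_j>-1/4$. For $S\subset\{1,2,3,4\}$ let $\boldsymbol\xi^S$ be the tuple in which $\xi_j$ is inverted for $j\in S$. We write $\sum^h$ for the harmonic average over $\mathcal F(q)$, and $\theta=7/64$.

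\begin{thm}\label{twisted}
Fix primitive characters $\chi_1,\dots,\chi_4$ and $T,\eps>0$. There is $\eta>0$ with the following property. Let $q$ be a large prime, $\ell<q$, and $\xi_j=(\chi_j,z_j)$, where $|\Re z_j|\le\eta$, $|\Im z_j|\le T$ and
\begin{equation}\label{sep}
\Big|\sum_je_jz_j\Big|\ge\frac1{\log q}\qquad\text{for all non-zero }(e_j)\in\{0,\pm1\}^4.
\end{equation}
Then
\[
I_q(\ell):=\sumh_f\lambda_f(\ell)\prod_{j=1}^4L_f(\xi_j)
=\sum_{|S|\ \mathrm{even}}\mathcal Z_\ell(\boldsymbol\xi^S)\prod_{j\in S}\xi_j(q)\gamma(\xi_j)+O\big(\ell^{1/2}q^{-1/2+\theta+\eps}\big).
\]
\end{thm}

The main term is the one predicted in \cite{CFKRS}. For trivial characters, asymptotic formulas with weaker error terms are in \cite{KMV,BF}, and upper bounds with this error term are in \cite{BK,Z2}. Our proof is built on the period identity of Michel and Venkatesh \cite{MVe}, in the form used by Zacharias \cite{Z2}.

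The other two ingredients concern real-valued functions $F=F_0+F_1$ and $G=G_0+G_1$ on the newforms of a given sign, defined in \eqref{FG}. They depend on a parameter $0<\delta\le10^{-3}$, which fixes the length of a mollifier. The product $FG$ vanishes whenever one of the four $L$-values does. We write $\langle\cdot\rangle$ and $\|\cdot\|_r$ for the average \eqref{avg} and its norms.

\begin{thm}\label{ub}
We have $\|F_0\|_{48/23}+\|G_0\|_{48/23}\ll_\delta1$.
\end{thm}

\begin{thm}\label{lb}
If $\delta$ is small enough and $q$ is large, then $\langle FG\rangle>0$ and
\[
2\langle FG\rangle^{1/2}-\|F_1+G_1\|_2\ge10^{-4}.
\]
\end{thm}

\subsection{Some ideas of proof}
A lower bound for $\langle FG\rangle$ gives no proportion by itself, since the average might come from a few forms with very large $L$-values. We cannot show that such forms contribute nothing. We show instead that they cannot contribute everything.

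Cut the approximate functional equation of each $L$-function at $q^u$, with $u$ just below $1/3$. The initial part has a bounded mollified sixth moment by the large sieve, so it does not concentrate on sparse sets. The terms $F_1$ and $G_1$ involve only the remaining range $q^u<n\le q^{1/2}$, and we can compute their mean squares. To make the main term larger than these, we multiply by initial segments of the $L$-functions, as Rudnick and Soundararajan \cite{RS} do for lower bounds of moments. We put two of the $L$-functions in $F$, together with the amplifier for the \emph{other} two, and do the reverse in $G$. The amplifiers then correlate with the $L$-functions in $\langle FG\rangle$, but not in $\|F_1+G_1\|_2$.

If each amplifier has length $q^a$, the main term wins when $a>1/2-u$. Theorem \ref{twisted} allows $2a<1/2-\theta$. There is room because $\theta<1/6$.

Section \ref{s2} defines $F$ and $G$ and deduces Theorem \ref{ub} from Theorem \ref{twisted}. Sections \ref{s3}--\ref{s5} prove Theorem \ref{twisted} and do not use Section \ref{s2}. We prove Theorem \ref{lb} in Section \ref{s6}, and Theorem \ref{main} and Corollary \ref{jac} in Section \ref{s7}.

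\subsection{Notation}
Throughout, $q$ is prime and $\LL=\log q$. Implied constants may depend on the fixed characters and on $t_j,T,\eps,\delta$. The harmonic weight $\omega_f$ is the reciprocal of $4\pi$ times the squared Petersson norm of $f$. Petersson's formula gives $\sum^h\lambda_f(n)\to\E\lambda(n)$ for fixed $n$. We use the large sieve inequality \cite[Theorem 2]{DI} in the form
\begin{equation}\label{ls}
\sumh_f\Big|\sum_{n\le Y}a_n\lambda_f(n)\Big|^2\ll\Big(1+\frac{Y^{1+\eps}}q\Big)\,\E\Big|\sum_{n\le Y}a_n\lambda(n)\Big|^2,
\end{equation}
where the expectation equals $\sum|a_n|^2$. By Kim and Sarnak \cite{KS}, $\theta$ is an admissible exponent towards the Ramanujan--Petersson conjecture at every place. For a product of twists $\xi=(\chi,z)$, with $\chi$ possibly imprimitive, we write $\zeta(\xi)=L(1+z,\chi)$.

\section{Upper bounds for mollified moments}\label{s2}

\subsection{The mollifier and the amplifier}
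Put $\psi_j=(\chi_j,it_j)$, and call $\psi_j$ \emph{real} if $\psi_j=\psi_j^{-1}$. Since $L_f(\psi_j^{-1})=\overline{L_f(\psi_j)}$, we may replace repeated twists by new non-real ones and assume that $\psi_i\ne\psi_j^{\pm1}$ for $i\ne j$. Choose $\epsilon_0=\pm1$ equal to $\chi_j(-q)$ for every real $\psi_j$, and put
\begin{equation}\label{avg}
\langle\Pi\rangle=\sumh_f(1+\epsilon_0\epsilon_f)\Pi(f).
\end{equation}
This is a positive measure of bounded mass. Choose $u_j$ with $u_j^{-2}=\epsilon_0\psi_j(q)\gamma(\psi_j)$, taking $u_j=1$ for real $\psi_j$. Then $|u_j|=1$. Write $\psi[a]$ for the twist $\psi$ with $a/\LL$ added to its parameter $z$, and define
\[
L_j(a)=u_jL_f(\psi_j[a])+\overline{u_j}L_f(\psi_j^{-1}[a]),\qquad Z_j=\tfrac12L_j(0)=\frac1{2\pi i}\oint L_j(a)\frac{da}{2a}.
\]
The Dirichlet coefficients of $L_j$ are real. If $\epsilon_f=\epsilon_0$, then $Z_j=u_jL_f(\psi_j)$ by \eqref{fe}.

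Fix smooth non-increasing functions $V,V_0,P$ on $\mathbb R$ which pass from $1$ to $0$ on the intervals $[0.32,0.325]$, $[0.185,0.19]$ and $[0,1]$ respectively. For such a function $h$, the transform $\widehat h(a)=\int h(x)e^{ax}dx$ decays rapidly on vertical lines in $\Re a>0$, and $h(x)=\frac1{2\pi i}\int_{(c)}\widehat h(a)e^{-ax}da$. With $c$ large and $\kappa=10^{-6}$, put
\begin{align*}
A_j&=\frac1{2\pi i}\int_{(c)}\widehat V(a)e^{\kappa a^2/\LL}L_j(a)\,da,\\
W_{ij}&=\frac1{2\pi i}\int_{(c)}\widehat{V_0}(a)L_i(a)L_j(a)\,da,\qquad
M_j=\frac1{2\pi i}\int_{(c)}\frac{\widehat P(b)}{L_f(\psi_j[b/\delta])}\,db.
\end{align*}
Then $W_{ij}$ is a real Dirichlet polynomial of length $q^{0.19}$, and $M_j$ is a Dirichlet polynomial of length $q^\delta$. The cutoff in $A_j$ is $V$ convolved with a probability density proportional to $\exp(-x^2\LL/4\kappa)$. Hence $A_j$ is real, and differs by $O(q^{-5})$ from a Dirichlet polynomial of length $q^{0.33}$.

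Let $\kappa_j=\int P'(x)^2dx$ if $\psi_j$ is real, and twice this otherwise. Put $\mathcal M=\prod_j(\delta/\kappa_j)^{1/2}|M_j|$ and
\begin{equation}\label{FG}
\begin{aligned}
F&=Z_1Z_3W_{24}\mathcal M,&\quad F_1&=(Z_1-A_1)(Z_3-A_3)W_{24}\mathcal M,&\quad F_0&=F-F_1,\\
G&=Z_2Z_4W_{13}\mathcal M,&G_1&=(Z_2-A_2)(Z_4-A_4)W_{13}\mathcal M,&G_0&=G-G_1.
\end{aligned}
\end{equation}

\subsection{A key lemma}
We evaluate mollified moments through averages of ratios, as in \cite{CS}. Computing each local expectation up to terms of degree four in $p^{-1/2}$ gives
\begin{equation}\label{ratio}
\E\,\frac{\prod_\nu L(\xi_\nu)}{\prod_\nu L(\xi'_\nu)}
=\mathcal A\cdot\frac{\prod_{\nu<\nu'}\zeta(\xi_\nu\xi_{\nu'})\prod_{\nu\le\nu'}\zeta(\xi'_\nu\xi'_{\nu'})}{\prod_{\nu,\nu'}\zeta(\xi_\nu\xi'_{\nu'})}.
\end{equation}
Here $\mathcal A$ is an Euler product which converges absolutely when all parameters have real part greater than $-1/4$. We use \eqref{ratio} to continue the left side to that region.

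Consider a product $\Pi$ of factors $Z_j,A_j,W_{ij}$ and $|M_j|^2$. Call it \emph{balanced} if each index $j$ occurs $2m_j$ times among the factors $Z,A,W$, where $m_j$ is the number of factors $|M_j|^2$. Call the factors $Z_j$ and $A_j$ \emph{long}.

\begin{lem}\label{key}
Let $\Pi$ be balanced.
\begin{enumerate}
\item If $\Pi$ has no factor $Z_j$, then its expectation in the random model is $O(1)$.
\item If $\Pi$ has four long factors and two factors $W$, then $\langle\Pi\rangle\ll1$. Up to $o(1)$, this average is obtained as follows. Insert the integrals above, replace $L_j(a)$ by $L_j(a)+e^{-a}L_j(-a)$ in each long factor, and apply \eqref{ratio}, keeping only its leading term as $\LL\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with (2). Number the long factors $\nu=1,\dots,4$. For a factor $Z_j$ use the circle $|a|=2^\nu$. For a factor $A_j$ use the line $\Re a=2^{\nu+4}$, which the Gaussian lets us truncate at $|\Im a|\le10^4\LL$ with error $O(q^{-50})$. On these contours \eqref{sep} holds for large $q$.

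By the Hecke relations, the remaining factors multiply out to $\sum_\ell c(\ell)\lambda_f(\ell)$, where $\ell\le q^{0.38+8\delta}\le q^{0.388}$ and $\sum|c(\ell)|\ell^{1/2}\ll q^{0.388+\eps}$. By \eqref{fe} we may replace $\epsilon_fL_f(\xi_4)$ by $\xi_4(q)\gamma(\xi_4)L_f(\xi_4^{-1})$. Two applications of Theorem \ref{twisted} therefore give
\[
\Big\langle\lambda_f(\ell)\prod_{\nu=1}^4L_f(\xi_\nu)\Big\rangle
=\sum_S\mathcal Z_\ell(\boldsymbol\xi^S)\prod_{\nu\in S}\epsilon_0\xi_\nu(q)\gamma(\xi_\nu)+O\big(\ell^{1/2}q^{-25/64+\eps}\big),
\]
where $S$ now runs over all sixteen subsets. Since $0.388<25/64$, the total error is $o(1)$.

If the $\xi_\nu$ have parameters with positive real part, Mellin inversion expresses $\sum_\ell c(\ell)\mathcal Z_\ell(\boldsymbol\xi)$ as an integral of \eqref{ratio}. We take the variables of the factors $W$ and $M$ on the line with real part $300$. By analytic continuation this identity holds for all the $\boldsymbol\xi^S$, as the long variables have $|\Re a|\le256$.

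On our contours \eqref{ratio} is $O(\LL^{O(1)})$. By the decay of the transforms we may assume that all variables are $O(\LL^{1/2})$. For $\xi=\psi_j^{\pm1}[a]$ we then have
\[
u_j^{\pm1}\epsilon_0\xi(q)\gamma(\xi)=u_j^{\mp1}e^{-a}\big(1+O(|a|/\LL)\big),
\]
which gives the stated replacement of $L_j(a)$.

A factor $\zeta$ in \eqref{ratio} has a pole near the origin exactly when it pairs $\psi_j$ with $\psi_j^{-1}$. It is then asymptotic to a constant multiple of $\LL$ divided by a linear form, and that form is bounded away from zero on our contours. The other factors $\zeta$ tend to non-zero constants. Suppose that $\psi_j$ is not real, and that $\psi_j^{\pm1}$ occurs $n_\pm$ times in the numerator, so $n_++n_-=2m_j$. The index $j$ then contributes $\LL$ to the power
\begin{equation}\label{power}
n_+n_-+m_j^2-m_j(n_++n_-)=-(n_+-m_j)^2.
\end{equation}
If $\psi_j$ is real, the power is $\binom{2m_j}2+\binom{2m_j+1}2-4m_j^2=0$. Thus the integrand is bounded by a fixed polynomial in the variables times the rapidly decaying transforms, and (2) follows by dominated convergence.

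For (1), put every variable on the line with real part $300$ and use the same count.
\end{proof}

\subsection{Proof of Theorem \ref{ub}}
Put $\widetilde W=W_{24}M_2M_4$. Up to a negligible error, $(A_jM_j)^3$ is a Dirichlet polynomial of length $q^{0.993}$, and $\widetilde W^4$ has length at most $q^{0.768}$. By \eqref{ls} and Lemma \ref{key}(1),
\[
\|A_jM_j\|_6\ll1,\qquad\|\widetilde W\|_8\ll1.
\]
Lemma \ref{key}(2) gives $\langle|Z_jM_j|^4|\widetilde W|^2\rangle\ll1$ for $j=1,3$. Now $F_0=(A_1Z_3+Z_1A_3-A_1A_3)W_{24}\mathcal M$. We write
\[
|A_1Z_3M_1M_3\widetilde W|=|A_1M_1|\cdot|Z_3M_3||\widetilde W|^{1/2}\cdot|\widetilde W|^{1/2}
\]
and apply H\"older's inequality with $\frac16+\frac14+\frac1{16}=\frac{23}{48}$. The second term is the same, and for the third we use $\frac16+\frac16+\frac18<\frac{23}{48}$. The function $G_0$ is treated in the same way. \qed

\section{Proof of Theorem \ref{twisted} - The moment as a period}\label{s3}

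By compactness we may restrict $z=(z_j)$ to a polydisc $\mathcal U$ of small radius $\eta$ about a purely imaginary point. Let $\rho=\rho(z)$ be the minimum of $1$ and the left sides of \eqref{sep}, and assume that $\rho>0$. The letter $B$, and the constants in exponents $O(\eta)$, are absolute. Let $N$ be the product of the conductors, and let $q>\max(N,\ell)$.

We regard $\xi_j$ as the idele class character whose value at a uniformizer of an unramified prime $p$ is $\xi_j(p)$. Let $X=\mathrm{PGL}_2(\Q)\backslash\mathrm{PGL}_2(\mathbb A)$ with its probability measure, and $K_p=\GL(\mathbb Z_p)$. Write $E^g(x)=E(xg)$, and put $\bq=\mathrm{diag}(q^{-1},1)\in\GL(\Q_q)$. A \emph{section of exponent $s$} is a smooth function $h$ with
\[
h\Big(\begin{pmatrix}a&*\\&d\end{pmatrix}x\Big)=\mu_1(a)\mu_2(d)h(x),
\]
where $\mu_1/\mu_2$ is $|\cdot|^{2s}$ times a character of finite order. We normalize the Casimir operator $\Omega$ to act on it by $s(1-s)$.

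For $x=\left(\begin{smallmatrix}a&*\\&d\end{smallmatrix}\right)k$, with $k$ in the standard maximal compact subgroup, let $y(x)=|a/d|$. Put
\[
H(x)=\max_{\gamma\in\GL(\Q)}y(\gamma x),\qquad\|g\|=\sup_x\frac{y(xg)}{y(x)}=\|g^{-1}\|.
\]
Let $\phi_f$ be the weight $2$ vector attached to $f$, with first Fourier coefficient $1$. Then $\int_X|\phi_f|^2$ is a constant multiple of $((q+1)\omega_f)^{-1}$.

\begin{lem}\label{RS}
If $\eta$ is small enough, there are Eisenstein series $E_1$ and $E_2$, unitarily induced from $(\xi_1,\xi_2)$ and $(1,(\xi_1\xi_2)^{-1})$, with the following properties. They are independent of $q$, holomorphic in $z\in\mathcal U$, spherical at primes not dividing $N$, and have weights with sum $2$. For $f\in\mathcal F(q)$,
\[
\int_XE_1E_2^{\bq}\,\overline{\phi_f}=c(z)\frac{\sqrt q}{q+1}L_f(\xi_1)L_f(\xi_2),
\]
where $c(z)\gg\rho^2$ is independent of $f$ and $q$.
\end{lem}

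\begin{proof}
We use flat sections, whose Eisenstein series are holomorphic near the unitary axis. Put $\nu=\xi_1\xi_2$. Unfolding $E_2$ gives a product of local Rankin--Selberg integrals \cite{J}. Let $L_p$ denote the Euler factor of $L_f(\xi_1)L_f(\xi_2)$. The Whittaker function of $E_1$ carries a normalizing factor $\zeta(\xi_1\xi_2^{-1})^{-1}$, which we set aside.

At $p\nmid Nq$ the local integral is
\[
\sum_{m\ge0}\frac{\lambda_f(p^m)(\xi_1*\xi_2)(p^m)}{p^{m/2}}=\Big(1-\frac{\xi_1(p)\xi_2(p)}p\Big)L_p.
\]
At $p\mid N$ take the newvector for $E_1$. For $E_2$ take the $K_1(p^n)$-invariant section supported on the product of the Borel subgroup and $K_1(p^n)$, with $n$ large. The integral is then the same sum, times a non-vanishing factor independent of $f$.

At infinity the representation generated by $\phi_f$ is fixed. The local trilinear form is not zero \cite{J}, and $\overline{\phi_f}$ generates this representation. So we can choose vectors of pure weight for which the integral is non-zero at the centre of $\mathcal U$. It converges absolutely nearby, and hence is non-zero on $\mathcal U$.

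At $q$, the translate by $\bq$ of the spherical section restricts to $K_q$ as
\[
q^{-1/2}\nu(q)+q^{1/2}\big(1-\nu(q)/q\big)\mathbf 1_{K_0(q)}.
\]
The constant contributes nothing because $f$ is new. The second term contributes $\frac{\sqrt q}{q+1}(1-\nu(q)/q)L_q$. Thus $c(z)$ is a non-vanishing holomorphic function divided by $\zeta(\xi_1\xi_2)\zeta(\xi_1\xi_2^{-1})$.
\end{proof}

The product of the constant terms of $E_1$ and $E_2^\bq$ is a sum of four sections, of exponents $s=1\pm z_1$ and $1\pm z_2$. Hence
\[
\Phi=\prod_s\big(\Omega-s(1-s)\big)(E_1E_2^\bq)
\]
decays rapidly in the cusp. The decay begins at height $q^2$, so $\|\Phi\|_{L^2}\ll q^B$. Since $\Omega\phi_f=0$, Lemma \ref{RS} holds for $\Phi$, now with $c(z)\gg\rho^6$. By Leibniz's rule, $\Phi$ is a finite sum of products $E_1E_2^\bq$, where $E_1$ and $E_2$ now denote fixed derivatives of the original series. Define $\Phi'$ from $\xi_3,\xi_4$ in the same way, with weight $-2$. It is a finite sum of products $E_3E_4^\bq$.

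Let $\mathrm{Pr}$ be the orthogonal projection onto the span of the $\phi_f$. Let $T_\ell$ be the normalized Hecke operator, composed with averaging over $K_p$ for $p\mid N$. It is convolution with a measure of mass $O(\ell^{1/2+\eta})$, supported on $\|g\|\le\ell$. There are no oldforms of weight $2$, and
\begin{equation}\label{period}
\int_X(\mathrm{Pr}\,T_\ell\Phi)\,\Phi'=c_1(z)\frac q{q+1}I_q(\ell),\qquad c_1(z)\gg\rho^{12},
\end{equation}
with $c_1$ independent of $q$ and $\ell$.

We next approximate $\mathrm{Pr}$ by a convolution. Let $\varphi$ be the conjugate of the matrix coefficient of a unit lowest weight vector in the weight $2$ discrete series of $\mathrm{PSL}_2(\mathbb R)$, multiplied by the formal degree. We have $\varphi(g)\ll\|g\|^{-1}$, and the ball $\|g\|\le R$ has volume $O(R)$. So the restriction $\varphi_R$ of $\varphi$ to this ball has $L^1$ norm $O(\log R)$.

Let $v$ be a unit vector of weight $2$ in an irreducible constituent of $L^2(\Gamma_0(q)\backslash\mathrm{PSL}_2(\mathbb R))$, and let $m_v(g)$ be its matrix coefficient. Then $\varphi_R$ acts on $v$ by the scalar $\int\varphi_Rm_v$. The spectral gap gives $m_v(g)\ll\|g\|^{-1/4}$ uniformly, so this scalar is $\int\varphi m_v+O(R^{-1/4})$. The complete integral equals $1$ for the discrete series of weight $2$. Otherwise it vanishes, because the Casimir eigenvalues differ. Therefore
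\begin{equation}\label{conv}
\int_X(\mathrm{Pr}\,T_\ell\Phi)\,\Phi'=\int\Big(\int_X\Phi^g\Phi'\Big)d\mu_R(g)+O\big(\ell q^BR^{-1/4}\big).
\end{equation}
The measure $\mu_R$ is independent of $q$ and has total variation $O(\ell^{1/2+\eta}\log R)$. It is supported on elements with $\|g\|\le\ell R$ which are trivial at all primes not dividing $N\ell$.

\section{Proof of Theorem \ref{twisted} - Regrouping the period}\label{s4}

For such $g$, the function $\Phi^g\Phi'$ is a finite sum of products $\Psi\,{\Psi'}^{\bq}$, where
\[
\Psi=E_1^gE_3,\qquad\Psi'=E_2^gE_4.
\]
Both $\Psi$ and $\Psi'$ are $K_q$-invariant and independent of $q$. In all estimates of size we multiply each series by the power of $|\det|$ which gives it a central character of finite order. This changes the final bounds only by $q^{O(\eta)}$.

We use the regularized integral of Zagier \cite{Za}, in the adelic form of \cite[Section 4.3]{MVe}. It is defined on smooth functions on $X$ which agree in the cusp, up to rapid decay, with a finite sum of sections of exponents different from $1$. It is linear, is invariant under $\GL(\mathbb A)$ and its Lie algebra, and extends the ordinary integral.

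The product of the constant terms of $E_1^g$ and $E_3$ is a sum of four sections, with exponents
\[
1+\tfrac12\big(\pm(z_1-z_2)\pm(z_3-z_4)\big).
\]
Since $\rho>0$, their Eisenstein series have no pole. Let $\mathcal E$ be the sum of these four series, and put $\Psi^\flat=\Psi-\mathcal E$. The remaining constant terms have exponents with real part $O(\eta)$, so $\Psi^\flat$ is square-integrable. Define $\mathcal E'$ and ${\Psi'}^\flat$ in the same way. Here the exponents are $1+\frac12(\pm(z_1+z_2)\pm(z_3+z_4))$. In the products considered below, the only exponents near $1$ are those just listed and the numbers $1\pm z_i\pm z_k$ with $i\le2<k$. None equals $1$.

The function $\Psi^\flat$ is orthogonal to every one-dimensional representation $\omega\circ\det$ with the same central character. Indeed, $E_1^g$ and $E_3\,\overline\omega(\det)$ have different Casimir eigenvalues, and each series in $\mathcal E$ has a non-zero eigenvalue. So all the corresponding regularized integrals vanish. The same holds for ${\Psi'}^\flat$. We write $L^2_0$ for the orthogonal complement of the one-dimensional representations.

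\begin{lem}\label{norm}
We have $\|\Psi^\flat\|_{L^2}+\|{\Psi'}^\flat\|_{L^2}\ll(\ell\|g\|)^{O(\eta)}$.
\end{lem}

\begin{proof}
We treat $\Psi^\flat$, as the two cases are alike. Let $p\ll\log2\ell$ be the least prime above $100$ not dividing $N\ell$. Let $T$ be convolution with the characteristic function of $K_p\,\mathrm{diag}(p,1)K_p$, of mass $p+1$. The four sections defining $\mathcal E$ are eigenfunctions of $T$, with eigenvalues $\Lambda$ satisfying $|\Lambda|\ge p^{0.9}-p^{0.1}$. On $L^2_0$ the norm of $T$ is at most $2p^{1/2+\theta}$. So $\mathcal D=\prod_\Lambda(T-\Lambda)$ annihilates $\mathcal E$, and has an inverse of norm at most $1$ on the $K_p$-invariant vectors of $L^2_0$. Hence
\[
\|\Psi^\flat\|_{L^2}\le\|\mathcal D\Psi\|_{L^2}.
\]

Let $\gamma$ and $\gamma'$ run over $\GL(\Q)$ modulo the Borel subgroup on the left. If $\gamma\ne\gamma'$, then $y(\gamma x)y(\gamma'x)\le1$. Writing $E^0$ for the constant term of $E$, we have
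\[
E_j(x)=\sum_{\gamma:\,y(\gamma x)>1}E_j^0(\gamma x)+O\big(H(x)^{-1}\big),\qquad E_j^0\ll y^{1/2+O(\eta)}\quad(y>1).
\]
We insert this in $\Psi(x)=E_1(xg)E_3(x)$ and obtain three kinds of terms. Note that $\int_XH^{1-\eta}\ll1$, and that $\mathcal D$ has norm $p^{O(1)}$ on $L^2$.

\emph{Terms containing an error.} We have $H(x)/H(xg)\le\|g\|$ and $H\gg1$. Hence
\[
H(xg)^{-1}H(x)^{1/2+O(\eta)}\ll\|g\|^{O(\eta)}H(x)^{1/2-\eta},
\]
and the same holds with $x$ and $xg$ exchanged. These terms have norm $O(\|g\|^{O(\eta)})$.

\emph{Terms $E_1^0(\gamma xg)E_3^0(\gamma x)$.} Without the conditions $y(\gamma x)>1$ and $y(\gamma xg)>1$, this product is annihilated by $\mathcal D$. After applying $\mathcal D$, a term therefore survives only if the smaller of the two heights lies in $[p^{-4},p^4]$. There are $p^{O(1)}$ such $\gamma$, and the larger height is at most $p^4\|g\|$. The result is
\[
\ll p^{O(1)}\|g\|^{O(\eta)}\big(H(x)+H(xg)\big)^{1/2-\eta},
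\]
which is acceptable.

\emph{Terms $E_1^0(\gamma'xg)E_3^0(\gamma x)$ with $\gamma'\ne\gamma$.} Here $y(\gamma x)y(\gamma'xg)\le\|g\|$. We claim that, for $Y,Y'\ge1$, the set of $x\in X$ with $y(\gamma x)>Y$ and $y(\gamma'xg)>Y'$ for some $\gamma\ne\gamma'$ has measure $O(1/YY')$. Unfold the sum over $\gamma$, so that $y(x)>Y$ and $\gamma'\ne1$, and integrate first over the unipotent subgroup. With $y=y(xg)$, the number of admissible $\gamma'$ has average
\[
\sum_{c\ge1}\phi(c)\,\mathrm{meas}\{v\in\mathbb R:Y'c^2(v^2+y^2)<y\}\le\sum_{c\le(Y'y)^{-1/2}}2\sqrt{y/Y'}\le\frac2{Y'},
\]
where $\phi$ is Euler's function. The region $y(x)>Y$ has measure $O(1/Y)$, which proves the claim. Summing over dyadic $Y,Y'$ with $YY'\le\|g\|$ shows that these terms have norm $O(\|g\|^{O(\eta)})$.
\end{proof}

For $S\subset\{1,2,3,4\}$ put $\xi_S=\prod_{j\in S}\xi_j$ and $\Lambda_S(q)=\xi_S(q)+\xi_{S^c}(q)/q$.

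\begin{lem}\label{dual}
There are continuous functions $c_S(g)$, independent of $q$, such that
\[
\reg\Psi\,{\Psi'}^\bq=\frac q{q+1}\sum_{|S|\ \mathrm{even}}\Lambda_S(q)c_S(g)+O\big((q\|g\|)^{O(\eta)}q^{\theta-1/2}\big).
\]
\end{lem}

\begin{proof}
We have
\[
\reg\Psi\,{\Psi'}^\bq=\reg\mathcal E^{\bq^{-1}}\Psi'+\reg\Psi^\flat{\mathcal E'}^{\bq}+\int_X\Psi^\flat({\Psi'}^\flat)^\bq.
\]
In each integral we may average the translated function over $K_q$. On $K_q$-invariant vectors of $L^2_0$, translation by $\bq$ followed by this average has norm at most $2q^{1/2+\theta}/(q+1)$. So Lemma \ref{norm} bounds the last integral.

A section which is spherical at $q$ and transforms by $\mu_1(a)\mu_2(d)|a/d|$ is an eigenfunction of these averaged translations. The eigenvalues for $\bq^{-1}$ and $\bq$ are respectively
\[
\frac{q\mu_2(q)+\mu_1(q)}{q+1}\qquad\text{and}\qquad\frac{q\mu_1(q)^{-1}+\mu_2(q)^{-1}}{q+1}.
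\]
The sections in $\mathcal E$ have $(\mu_1,\mu_2)=(\xi_{S^c},\xi_S)$, where $S=\{i,k\}$ with $i\le2<k$. Those in $\mathcal E'$ have $(\mu_1,\mu_2)=(\xi_S^{-1},\xi_{S^c}^{-1})$, where $S$ is $\emptyset$, $\{1,2\}$, $\{3,4\}$ or $\{1,2,3,4\}$. These are the eight even subsets.
\end{proof}

\section{Proof of Theorem \ref{twisted} - The main terms}\label{s5}

Combining \eqref{period}, \eqref{conv} and Lemma \ref{dual}, we find numbers $C_S(R)$, depending on $\ell$ and $z$ but not on $q$, such that
\begin{equation}\label{pre}
I_q(\ell)=\sum_{|S|\ \mathrm{even}}\Lambda_S(q)C_S(R)+O\Big(\rho^{-12}\ell^{1/2}(qR)^{O(\eta)}\big(q^{\theta-1/2}+q^BR^{-1/4}\big)\Big)
\end{equation}
for every prime $q>\max(N,\ell)$ and every $R\ge2$. We do not compute the $C_S(R)$. We determine their limits by varying $q$.

\subsection{Removing the truncation}
Let $Q>\max(N,\ell)$ be large, with $\rho\ge1/\log Q$, and put $R(Q)=Q^{4B+4}$. Write $z_S=\sum_{j\in S}z_j$, and fix $h>0$ so small that $h|z_S|\le1$ on $\mathcal U$. By the prime number theorem in progressions, there are primes $q_0,\dots,q_7>Q$, all congruent to $1$ modulo $N$, with
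\[
\log q_n=\log Q+nh+O\big(\exp(-(\log Q)^{1/3})\big).
\]
Then
\[
\Lambda_S(q_n)=Q^{-z_S}\Big(e^{-nhz_S}+O\big(\exp(-(\log Q)^{1/3})\big)\Big).
\]
The eight numbers $z_S$ are $\rho$-separated, so the Vandermonde matrix $(e^{-nhz_S})$ has an inverse of norm $O(\rho^{-7})$. Hence $(\Lambda_S(q_n))$ has an inverse of norm $O(\rho^{-7}Q^{O(\eta)})$.

Apply \eqref{pre} at each $q_n$, with both $R(Q)$ and $R(2Q)$, and subtract. This gives
\[
C_S(R(2Q))-C_S(R(Q))\ll\rho^{-19}\ell^{1/2}Q^{\theta-1/2+O(\eta)}.
\]
The same bound holds with $2Q$ replaced by any number in $[Q,2Q]$. So $C_S(R)$ tends to a limit $C_S$. Summing over $Q=q,2q,4q,\dots$ and using \eqref{pre} once more, we obtain, for $\rho\ge1/\log q$,
\begin{equation}\label{post}
I_q(\ell)=\sum_{|S|\ \mathrm{even}}\Lambda_S(q)C_S+O\big(\ell^{1/2}q^{\theta-1/2+O(\eta)}\big).
\end{equation}
Moreover, $(C_S)$ is the locally uniform limit, as $Q\to\infty$, of the inverse of $(\Lambda_S(q_n))$ applied to $(I_{q_n}(\ell))$. Thus each $C_S$ is holomorphic on the connected open set $\{z\in\mathcal U:\rho(z)>0\}$.

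\subsection{Identifying the constants}
Fix $\ell$ and twists whose parameters all have positive real part. By the approximate functional equation, $L_f(\xi_j)$ is a Dirichlet polynomial of length $q^{1/2+\eps}$, plus a dual sum of that length which is smaller by a power of $q$. Applying \eqref{ls} to squares, we see that $L_f(\xi_j)$ differs from its partial sum over $n\le Y$ by $O(Y^{-c}+q^{-c})$ in the harmonic $L^4$ norm, for some $c>0$. Letting $q\to\infty$ and then $Y\to\infty$, Petersson's formula gives $I_q(\ell)\to\mathcal Z_\ell(\boldsymbol\xi)$.

Now fix an even set $S$. Take $z\in\mathcal U$ with $\rho(z)>0$, with $\Re z_j<0$ for $j\in S$, and with $\Re z_j>0$ for $j\notin S$. By \eqref{fe} and the previous paragraph,
\[
\frac{I_q(\ell)}{\xi_S(q)}\longrightarrow\mathcal Z_\ell(\boldsymbol\xi^S)\prod_{j\in S}\gamma(\xi_j)\qquad(q\to\infty).
\]
For this $z$ the term $\xi_S(q)$ dominates all the others in \eqref{post}, so the limit also equals $C_S$. By analytic continuation the two expressions agree wherever $\rho>0$.

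Finally, the Euler product gives $C_S\ll\rho^{-6}\ell^{O(\eta)}$, so we may replace $\Lambda_S(q)$ by $\xi_S(q)$ in \eqref{post}. Taking $\eta$ small in terms of $\eps$ proves Theorem \ref{twisted}. \qed

\section{The lower bound for the mollified moment}\label{s6}

We now prove Theorem \ref{lb}. Each of $FG$, $F_1^2$, $G_1^2$ and $F_1G_1$ is a linear combination of products covered by Lemma \ref{key}(2), with every $m_j=1$. Thus each index $j$ carries two numerator variables $a,a'$ and two mollifier variables $b/\delta,b'/\delta$.

By \eqref{power}, a non-real $\psi_j$ contributes only when one numerator has the twist $\psi_j$ and the other has $\psi_j^{-1}$. There are two such choices, and in each the phases $u_j$ cancel. The leading term of \eqref{ratio} is a constant times a product of rational functions, one for each $j$. For non-real and real $\psi_j$ these are respectively
\[
\frac{(\delta a+b')(\delta a'+b)}{\delta(a+a')(b+b')}\qquad\text{and}\qquad
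\frac{(\delta a+b)(\delta a+b')(\delta a'+b)(\delta a'+b')}{4\delta\,bb'(a+a')(b+b')}.
\]
The constant is $1$. Indeed, when $\delta a=b$ and $\delta a'=b'$ for every $j$, both the ratio in \eqref{ratio} and these functions are identically $1$. For real $\psi_j$ there is a further factor $4$, since $L_j(a)=2L_f(\psi_j[a])$.

Now let $\delta\to0$. We have
\[
\frac1{(2\pi i)^2}\iint\widehat P(b)\widehat P(b')\frac{bb'}{b+b'}\,db\,db'=\int_0^\infty P'(x)^2dx.
\]
With the normalization of $\mathcal M$, each index therefore contributes $1/(a+a')$ in the limit. The passage to the limit is justified because, after this normalization, the integrand is a polynomial in $\delta$.

It remains to add the reflected terms from the long factors. Put $e_a(x)=e^{-ax}+e^{-a(1-x)}$. When neither variable is long, when only $a$ is long, and when both are long, the contribution of an index is respectively
\begin{align*}
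\frac1{a+a'}&=\int_0^\infty e^{-ax}e^{-a'x}\,dx,\\
\frac1{a+a'}+\frac{e^{-a}}{a'-a}&=\int_0^\infty e_a(x)e^{-a'x}\,dx,\\
\frac{1-e^{-a-a'}}{a+a'}+\frac{e^{-a}-e^{-a'}}{a'-a}&=\int_0^{1/2}e_a(x)e_{a'}(x)\,dx.
\end{align*}
Denote by $x_j$ the variable $x$ belonging to the index $j$, and integrate over the remaining contours. The factor $W_{ij}$ becomes $V_0(x_i+x_j)$, so in every case $x_j$ is confined to $[0,1/2]$. The factor $Z_j$ becomes $e_0/2=1$, and $A_j$ becomes $V(x_j)+V(1-x_j)=V(x_j)$. Put
\[
\alpha=\int_0^\infty\!\!\int_0^\infty V_0(x+x')\,dx\,dx'\ge\frac{0.185^2}2,\qquad
\beta=\int_0^{1/2}(1-V(x))^2dx\le0.18.
\]
Letting first $q\to\infty$ and then $\delta\to0$, we obtain
\[
\langle FG\rangle\to\alpha^2,\qquad
\langle F_1^2\rangle,\ \langle G_1^2\rangle\to\beta^2\int_0^\infty\!\!\int_0^\infty V_0(x+x')^2dx\,dx'\le\alpha\beta^2,\qquad
\langle F_1G_1\rangle\to0.
\]
The last limit holds because $1-V$ vanishes on $[0,0.19]$. Hence the limit of $2\langle FG\rangle^{1/2}-\|F_1+G_1\|_2$ is at least
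\[
\sqrt{2\alpha}\,\big(\sqrt{2\alpha}-\beta\big)\ge0.185\cdot0.005>10^{-4},
\]
which proves Theorem \ref{lb}. \qed

\section{The proof of Theorem \ref{main} and Corollary \ref{jac}}\label{s7}

Fix $\delta$ as in Theorem \ref{lb}. Let $\mathcal N$ be the set of $f$ with $\epsilon_f=\epsilon_0$ for which all four $L$-values are non-zero. On the support of \eqref{avg}, the functions $F$ and $G$ are real, and $FG$ vanishes outside $\mathcal N$. Since $4FG\le(F+G)^2$, the inequalities of Minkowski and H\"older give
\[
2\langle FG\rangle^{1/2}\le\|(F+G)\mathbf 1_{\mathcal N}\|_2
\le\|F_1+G_1\|_2+\|F_0+G_0\|_{48/23}\,\langle\mathbf 1_{\mathcal N}\rangle^{1/48}.
\]
By Theorems \ref{ub} and \ref{lb}, it follows that $\sum_{f\in\mathcal N}\omega_f\gg1$.

We have $\omega_f\asymp1/(qL(1,\mathrm{Sym}^2f))$, and the harmonic average of $L(1,\mathrm{Sym}^2f)^{-1}$ is bounded by the moment formula of Cogdell and Michel \cite{CM}. Thus $\sum_f\omega_f^2\ll1/q$, and Cauchy's inequality gives $|\mathcal N|\gg q$. This proves Theorem \ref{main}.

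For Corollary \ref{jac}, note that an abelian group of order at most $7$ has at most four characters up to complex conjugation. Theorem \ref{main} therefore gives $\gg_Kq$ forms $f$ such that $L(1/2,f\otimes\chi)\ne0$ for every character $\chi$ of $K$. By Shimura's theorem \cite{Sh}, the set of all such forms is stable under Galois conjugation. It corresponds to a quotient $A$ of $J_0(q)$ over $\Q$, whose dimension is the number of these forms. Every twist of $L(s,A)$ by a character of $K$ is non-zero at the centre, so $A(K)$ is finite by Kato's theorem \cite[Corollary 14.3]{Ka}. \qed

\end{document}
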